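\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem 1*}
\newtheorem*{thmB}{Theorem 2*}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\D}{\Delta}
\newcommand{\X}{\overline{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Fixed energy inverse scattering]{Boundary Reconstruction and Uniqueness for Fixed Energy Inverse Scattering on Asymptotically Hyperbolic Manifolds}
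\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an orientable asymptotically hyperbolic surface is determined up to isometry by its scattering matrix at a single energy. Neither the topology nor the metric near infinity is assumed to be known. In dimensions three and higher we recover potentials and conformal factors on hyperbolic space and, more generally, for conformally Euclidean metrics on convex domains. The starting point is the boundary reconstruction method of Cheng and R\"uland \cite{CR25} for degenerate elliptic extensions. Carried to infinite order, it allows us to test the data against complex geometrical optics solutions which blow up at an arbitrary polynomial rate at the boundary.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This article addresses the question of whether an asymptotically hyperbolic manifold can be recovered from its scattering matrix at \emph{one} energy. This is the Calder\'on problem for a boundary which lies at infinity. We answer the question for orientable surfaces and, in higher dimensions, for conformally Euclidean metrics on convex domains.

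We first describe the setting. Let $\X$ be a smooth, compact, connected manifold of dimension $n+1\geq 2$ with interior $X$, non-empty boundary $Y$ and boundary defining function $\rho$. A metric $g$ on $X$ is \emph{asymptotically hyperbolic} if $\bar g:=\rho^2 g$ extends to a smooth metric on $\X$ with $|d\rho|_{\bar g}=1$ on $Y$. Let $V\in \rho C^\infty(\X)$ be real-valued and consider
\begin{align}
\label{eq:main}
(-\D_g+V-E)U=0 \mbox{ in } X, \qquad E=\frac{n^2}{4}-\nu^2,\quad \re \nu\geq 0.
\end{align}
We call $\nu$ \emph{admissible} if $2\nu\notin\Z$ and $E$ is not an $L^2$ eigenvalue of $-\D_g+V$. This includes all scattering energies $E>n^2/4$. If $\nu$ is admissible, then for each $f\in C^\infty(Y)$ there is exactly one solution of \eqref{eq:main} of the form
\begin{align*}
U=\rho^{\frac n2-\nu}F+\rho^{\frac n2+\nu}G,\qquad F,G\in C^\infty(\X),\quad F|_Y=f.
\end{align*}
The \emph{scattering matrix} is the map $S_{g,V}(\nu):f\mapsto G|_Y$. It depends on $\rho$ only through the metric $h$ which $\bar g$ induces on $Y$. When comparing two manifolds, we normalize the defining functions so that they induce the same $h$. For surfaces this is always possible, since all metrics on a curve are conformal.

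The scattering matrices at \emph{all} energies determine the manifold \cite{S05}. At one energy, outside of a discrete set, they determine Taylor series at $Y$ \cite{JS00}. The global fixed energy results which we are aware of require a compactly supported perturbation, the Einstein equation, or separation of variables (see Section \ref{sec:lit}). Our first result needs no such structure.

\begin{thm}[Surfaces]
\label{thm:2D}
Let $(X_1,g_1)$, $(X_2,g_2)$ be orientable asymptotically hyperbolic surfaces with the same boundary $Y$, and let $V_1,V_2$ be potentials as above. Assume that $S_{g_1,V_1}(\nu)=S_{g_2,V_2}(\nu)$ for one $\nu$ which is admissible for both. Then there are a diffeomorphism $\Psi:\X_1\to\X_2$ with $\Psi|_Y=\mathrm{id}$ and a positive function $c\in C^\infty(\X_1)$ with $c|_Y=1$ such that
\begin{align}
\label{eq:gauge}
\Psi^*g_2=c\,g_1,\qquad c\,(V_2\circ\Psi-E)=V_1-E.
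\end{align}
\end{thm}

The conclusion is optimal, because the transformations \eqref{eq:gauge} preserve the solutions of \eqref{eq:main} and the scattering matrix. Admissibility implies that $E\neq0$. Hence, in the absence of potentials, \eqref{eq:gauge} forces $c=1$.

\begin{cor}
\label{cor:isom}
Two orientable asymptotically hyperbolic surfaces with $S_{g_1,0}(\nu)=S_{g_2,0}(\nu)$ for one admissible $\nu$ are isometric by a map which is the identity at infinity.
\end{cor}

In higher dimensions we obtain a counterpart of the theorem of Sylvester and Uhlmann \cite{SU87}.

\begin{thm}[Higher dimensions]
\label{thm:nD}
Let $n+1\geq3$ and let $X\subset\R^{n+1}$ be a bounded convex domain with smooth boundary $Y$. For $j\in\{1,2\}$ let $g_j=\rho_j^{-2}|dz|^2$, where $\rho_j$ is a defining function with $|\nabla\rho_j|=1$ on $Y$. Assume that $S_{g_1,V_1}(\nu)=S_{g_2,V_2}(\nu)$ for one $\nu$ which is admissible for both.
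\begin{itemize}
\item[(i)] If $g_1=g_2$, then $V_1=V_2$.
\item[(ii)] If $V_1=V_2=0$ and $4E\neq(n-1)k(k-n)$ for all $k\in\N$, then $g_1=g_2$.
\end{itemize}
\end{thm}

For the unit ball and $\rho=(1-|z|^2)/2$, part (i) says that every potential $V\in\rho C^\infty(\X)$ on hyperbolic space is determined by the scattering matrix at any one admissible energy. We do not treat general metrics in dimensions $n+1\geq 3$, non-orientable surfaces, or data on a part of $Y$.

\subsection{Main ideas}

\subsubsection{Reduction to a class of singular elliptic PDE}
With $w:=\rho^{-\frac{n-1}{2}}$ and $u:=wU$, equation \eqref{eq:main} becomes $Lu=0$, where
\begin{align}
\label{eq:L}
L=-\D_{\bar g}+q,\qquad q=\frac{\D_{\bar g}w}{w}+\frac{V-E}{\rho^2}.
\end{align}
Let $x$ be a defining function which equals the $\bar g$-distance to $Y$ near $Y$. Then
\begin{align}
\label{eq:hardy}
x^2q\in C^\infty(\X),\qquad x^2q|_Y=\nu^2-\tfrac14 .
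\end{align}
From now on we fix $\nu$ with $\re\nu\geq0$ and $2\nu\notin\Z$. Any operator $L=-\D_{\bar g}+q$ with a complex-valued $q$ satisfying \eqref{eq:hardy} will be called a \emph{Hardy operator}. We set
\begin{align*}
\A:=x^{\frac12-\nu}C^\infty(\X)+x^{\frac12+\nu}C^\infty(\X),\qquad \gamma_\pm\big(x^{\frac12-\nu}F_-+x^{\frac12+\nu}F_+\big):=F_\pm|_Y .
\end{align*}
We say that $L$ is \emph{well-posed} if for each $F\in C^\infty(\X)$ vanishing to infinite order on $Y$ the equation $Lu=F$ has a unique solution in $x^{\frac12+\nu}C^\infty(\X)$. In this case the generalized Dirichlet-to-Neumann map $S_L:\gamma_-u\mapsto\gamma_+u$, where $u\in\A$ and $Lu=0$, is defined on $C^\infty(Y)$ (see Lemma \ref{lem:forward}). For the operator \eqref{eq:L} we have $S_L=S_{g,V}(\nu)$. We prove the following PDE versions of our results.

\begin{thmA}
Let $(\X_j,\bar g_j)$, $j\in\{1,2\}$, be compact, connected, orientable surfaces with the same boundary $Y$ and the same induced metric on $Y$. Let $L_j=-\D_{\bar g_j}+q_j$ be well-posed Hardy operators with $S_{L_1}=S_{L_2}$. Then there is a diffeomorphism $\Psi:\X_1\to\X_2$ with $\Psi|_Y=\mathrm{id}$ such that $\Psi^*\bar g_2=c\,\bar g_1$ and $q_1=c\,(q_2\circ\Psi)$ for a smooth function $c>0$.
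\end{thmA}

\begin{thmB}
Let $X\subset\R^{n+1}$, $n+1\geq3$, be a bounded convex domain with smooth boundary. If $L_j=-\D+q_j$, $j\in\{1,2\}$, are well-posed Hardy operators with $S_{L_1}=S_{L_2}$, then $q_1=q_2$.
\end{thmB}

\subsubsection{From the boundary to the interior}
For $\nu\in(0,1)$, multiplication by $x^{\frac12-\nu}$ turns the Caffarelli--Silvestre equation $\nabla\cdot x^{1-2\nu}\nabla v=0$ from \cite{CS07} into an equation for a Hardy operator. For such extension problems, Cheng and R\"uland \cite{CR25} recover the metric on the boundary by means of oscillating approximate solutions with Bessel profiles, building on \cite{B01,NT01}. We adopt their construction. In our setting the coefficients depend on the normal variable and $\nu$ is complex. The higher order terms of the expansion then show that $q_1-q_2$ vanishes to infinite order on $Y$.

This information is the key to the interior problem. The potential $q$ is critical with respect to Hardy's inequality and is not small, so the usual Carleman estimates cannot absorb it. They can if the weight contains a factor $x^{-K}$ with $K$ large. The resulting complex geometrical optics solutions may blow up like $x^{-K}$, and $S_L$ does not act on them directly. However, once the two operators agree to infinite order, \emph{every} solution of $L_1$ of polynomial growth has a partner for $L_2$ which agrees with it to infinite order (Proposition \ref{prop:transfer}). The blow-up is then harmless.

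On surfaces we have to find the conformal structure as well. We show that the partner of a solution of size $e^{\tau\varphi_1}$, with $\varphi_1$ harmonic, is at most of size $e^{\tau\varphi_2}$ up to polynomial factors, where $\varphi_2$ is harmonic on the second surface and has the same boundary values. A comparison in a thin boundary layer then forces the normal derivatives of $\varphi_1$ and $\varphi_2$ to coincide.

\subsection{Applications}

\subsubsection{Simultaneous recovery of the metric and the potential}
A second energy separates the two unknowns.

\begin{thm}
\label{thm:two}
In the setting of Theorem \ref{thm:2D} or Theorem \ref{thm:nD}, assume that the scattering matrices agree at two distinct admissible energies. Then $\Psi^*g_2=g_1$ and $V_2\circ\Psi=V_1$ in the first case, and $g_1=g_2$ and $V_1=V_2$ in the second case.
\end{thm}

\subsubsection{The Calder\'on problem for degenerate conductivities}
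We also obtain interior uniqueness for extension type equations whose scalar coefficient depends on all variables. Let $\nu\in(0,1)\setminus\{\frac12\}$ and $\sigma=x^{1-2\nu}a$ with $0<a\in C^\infty(\X)$. For $f\in C^\infty(Y)$ let $v\in C(\X)\cap C^\infty(X)$ solve $\nabla\cdot\sigma\nabla v=0$ with $v|_Y=f$, and set $\Lambda_\sigma f:=\lim_{x\to0}\sigma\p_xv$.

\begin{thm}
\label{thm:cond}
Let $X$ be as in Theorem \ref{thm:nD} and let $\sigma_j=x^{1-2\nu}a_j$ be as above. If $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$, then $\sigma_1=\sigma_2$.
\end{thm}

\subsection{Relation to the literature}
\label{sec:lit}

Scattering theory on asymptotically hyperbolic manifolds rests on the work of Mazzeo and Melrose \cite{MM87}, see also \cite{GZ03}. Its link with the extension of \cite{CS07} is due to Chang and Gonz\'alez \cite{CG11}. The closest earlier result is that of Joshi and S\'a Barreto \cite{JS00}, who computed the symbol of differences of scattering matrices. For energies outside of a discrete set their work contains the boundary determination in Proposition \ref{prop:bdry}. The proof given here covers every $\nu$ with $2\nu\notin\Z$. Global uniqueness from all energies was proved in \cite{S05,HS15}. At a fixed energy it is known for compactly supported potentials on hyperbolic space \cite{I04}, for even-dimensional Einstein manifolds at $E=0$ \cite{GS09}, and for Liouville surfaces \cite{DKN15}. On surfaces with Euclidean ends, the fixed energy result of \cite{GST11} assumes rapid decay of the potential, and the plane carries transparent potentials of Schwartz class \cite{GN95}.

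For bounded $q$ our question is the classical Calder\'on problem, see \cite{SU87} for Euclidean domains and \cite{B08,IUY10,GT11,CLT24} for two dimensions. Recent preprints treat smooth metrics \cite{O26} and smooth potentials \cite{CJLT26} on general compact manifolds of dimension at least three. These results concern operators which are regular up to the boundary. They do not apply to \eqref{eq:hardy} unless the coefficients are already known to agree near $Y$, which equality of Taylor series does not provide. On the nonlocal side, we mention the interior result \cite{FKU26} and the boundary determination in \cite{GG26}.

Several of our tools are borrowed. The weights $x^{-K}$ appear in Mazzeo's unique continuation theorem \cite{M91}, and inequality \eqref{eq:horm} is H\"ormander's \cite{H65}. The passage from Carleman estimates to special solutions follows \cite{KSU07}. The quadratic phase in Section \ref{sec:buk} is Bukhgeim's \cite{B08}, and the corrector used there follows \cite{IUY10,GT11}. The idea of recovering a conformal structure, in the presence of a potential, from the phases of such solutions appears in \cite{CLT24}. That argument uses Cauchy data on the boundary, which our solutions do not have.

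\subsection{Outline of the article}
Section \ref{sec:prelim} fixes the notation and recalls the direct problem. In Section \ref{sec:bdry} we prove the boundary reconstruction result and deduce its consequences for solutions of polynomial growth. Section \ref{sec:2D} contains the proofs of Theorems 1* and \ref{thm:2D}, and Section \ref{sec:nD} those of Theorems 2* and \ref{thm:nD}. Theorems \ref{thm:two} and \ref{thm:cond} are proved in Section \ref{sec:appl}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Collars and growth conditions}
We use the following conventions.
\begin{itemize}
\item We write $\N=\{1,2,\dots\}$. The symbol $\|\cdot\|$ denotes the $L^2(X)$ norm with respect to a smooth metric on $\X$.
\item We take $0<x\leq1$ in $X$. Normal coordinates identify $\{x<\epsilon_0\}$ with the collar $[0,\epsilon_0)\times Y$, in which $\bar g=dx^2+h(x)$. If two manifolds have the same boundary, we identify their collars in this way.
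\item A function is \emph{flat} if it is smooth up to $Y$ and vanishes there to infinite order. A smooth function on $X$ is \emph{tempered} if each of its derivatives is bounded by some power of $x^{-1}$. The product of a flat and a tempered function is flat.
\item We fix $\chi\in C^\infty([0,\infty);[0,1])$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$.
\end{itemize}
Let $L$ be a Hardy operator, $Lu=0$ and $\tau\geq1$. Interior elliptic estimates on the ball $B$ with centre $p$ and radius $c\,x(p)/\tau$, for a small constant $c$, give
\begin{align}
\label{eq:interior}
|\nabla^ku(p)|\leq C_k\big(\tau/x(p)\big)^{k+\frac{n+1}{2}}\|u\|_{L^2(B)}.
\end{align}
In particular, $u$ is tempered if $\|x^Ku\|<\infty$ for some $K$. By the same argument, this also holds for solutions of $\db u=F$ on a surface if $F$ is tempered.

\subsection{Function spaces and well-posedness}
We quote the solvability of the direct problem from \cite{MM87,M91}, see also \cite{JS00,GZ03}.

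\begin{prop}[Well-posedness]
\label{prop:wp}
Let $g$, $V$, $E$ be as in \eqref{eq:main}, with $2\nu\notin\Z$. The following are equivalent, and they hold if $\re\nu=0$.
\begin{itemize}
\item[(a)] $\nu$ is admissible.
\item[(b)] Equation \eqref{eq:main} has no non-zero solution in $\rho^{\frac n2+\nu}C^\infty(\X)$.
\item[(c)] For each flat $F$ there is a unique $U\in\rho^{\frac n2+\nu}C^\infty(\X)$ with $(-\D_g+V-E)U=F$.
\end{itemize}
\end{prop}

Thus the operator \eqref{eq:L} is well-posed for admissible $\nu$. We regard $\A$ and $x^{-1}\A$ as Fr\'echet spaces, namely as quotients of $C^\infty(\X)^2$. Green's formula reads
\begin{align}
\label{eq:green}
\int_{\{x>\epsilon\}}(vLu-uLv)\,dV_{\bar g}=W^\epsilon(u,v):=\int_{\{x=\epsilon\}}(v\p_xu-u\p_xv)\,dS .
\end{align}

\begin{lem}
\label{lem:forward}
Let $L$ be a Hardy operator.
\begin{itemize}
\item[(a)] If $u\in\A$, $Lu$ is flat and $\gamma_-u=0$, then $u\in x^{\frac12+\nu}C^\infty(\X)$. If also $\gamma_+u=0$, then $u$ is flat.
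\item[(b)] If $L$ is well-posed, then $(L,\gamma_-):\A\to x^{-1}\A\times C^\infty(Y)$ is an isomorphism of Fr\'echet spaces.
\item[(c)] Let $u,v\in\A$, with $Lu$ flat, $\gamma_-u=0$ and $Lv=0$. Then $\int_XvLu\,dV_{\bar g}=2\nu\int_Y\gamma_+u\,\gamma_-v\,dS$.
\end{itemize}
\end{lem}

\begin{proof}
For an integer $j\geq0$ and $f\in C^\infty(Y)$ we have in the collar
\begin{align}
\label{eq:indicial}
L\big(x^{\frac12\pm\nu+j}f\big)\in-j(j\pm2\nu)\,x^{-\frac32\pm\nu+j}f+x^{-\frac12\pm\nu+j}C^\infty .
\end{align}
The factor $j(j\pm2\nu)$ is non-zero for $j\geq1$, and the powers belonging to the two signs are distinct. Hence, the two Taylor series in the expansion of $u$ are determined by $\gamma_\pm u$ and by the expansion of $Lu$. This gives (a).

By \eqref{eq:indicial} and Borel's lemma, we can solve $Lu=F\in x^{-1}\A$, $\gamma_-u=f$ up to a flat error. Well-posedness removes this error. Together with (a), it also gives uniqueness. Thus (b) follows from the open mapping theorem. For (c), we insert the expansions of $u$ and $v$ into \eqref{eq:green} and let $\epsilon\to0$.
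\end{proof}

\section{The Boundary Problem -- Reconstruction to Infinite Order and Tempered Solutions}
\label{sec:bdry}

The aim of this section is the following result and its consequence, Proposition \ref{prop:transfer}.

\begin{prop}[Boundary reconstruction]
\label{prop:bdry}
Let $L_j=-\D_{\bar g_j}+q_j$ be well-posed Hardy operators on manifolds $\X_j$ with the same boundary. Assume that $\bar g_1-\bar g_2$ is flat in the collar and that $S_{L_1}=S_{L_2}$. Then $q_1-q_2$ is flat in the collar.
\end{prop}

We fix a chart $y\in\R^n$ on $Y$, a smooth function $\eta$ compactly supported in this chart, and $\alpha\in\R^n\setminus\{0\}$. We set
\begin{align*}
f_N(y):=\eta(y)e^{iN\alpha\cdot y},\qquad\kappa(y):=|\alpha|_{h(0,y)} .
\end{align*}

\subsection{Construction of approximate solutions -- the model equation}
Let $\cS$ be the space of smooth functions of $(y,t)\in\R^n\times[0,\infty)$ which vanish for $y\notin\supp\eta$ and all of whose derivatives decay rapidly as $t\to\infty$. We put $\cS_\nu:=t^{\frac12-\nu}\cS+t^{\frac12+\nu}\cS$ and define $\gamma_\pm$ on $\cS_\nu$ as on $\A$. The model operator is
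\begin{align*}
\cL_0:=-\p_t^2+\frac{\nu^2-\frac14}{t^2}+\kappa(y)^2 .
\end{align*}
Below, $I_\nu$ and $K_\nu$ are the modified Bessel functions, see \cite[Chapter 10]{NIST}.

\begin{lem}
\label{lem:ode}
\begin{itemize}
\item[(a)] Let $e(y,t):=\frac{2^{1-\nu}}{\Gamma(\nu)}\kappa^\nu t^{\frac12}K_\nu(\kappa t)$ and $v_0:=\eta e$. Then $v_0\in\cS_\nu$, $\cL_0v_0=0$, $\gamma_-v_0=\eta$ and
\begin{align*}
\gamma_+v_0=d_\nu\kappa^{2\nu}\eta,\qquad d_\nu:=2^{-2\nu}\Gamma(-\nu)/\Gamma(\nu)\neq0 .
\end{align*}
\item[(b)] For $F\in t^{-1}\cS_\nu$ there is a unique $v\in\cS_\nu$ with $\cL_0v=F$ and $\gamma_-v=0$.
\item[(c)] If $F=t^{k-2}v_0$ with $k\in\N$, then $\gamma_+v=b_{k,\nu}\kappa^{2\nu-k}\eta$, where
\begin{align*}
b_{k,\nu}:=\frac{2^{k-2-2\nu}\,\Gamma(\frac k2)^2\,\Gamma(\frac k2+\nu)\,\Gamma(\frac k2-\nu)}{\nu\,\Gamma(\nu)^2\,\Gamma(k)}\neq0 .
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
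Part (a) follows from the series expansion of $K_\nu$ at $0$ and from its exponential decay.

For (b), the analogue of \eqref{eq:indicial} and Borel's lemma reduce the existence to the case in which $F\in\cS$ vanishes to infinite order at $t=0$. Variation of constants then gives the solution
\begin{align*}
v=t^{\frac12}K_\nu(\kappa t)\int_0^t r^{\frac12}I_\nu(\kappa r)F(y,r)\,dr+t^{\frac12}I_\nu(\kappa t)\int_t^\infty r^{\frac12}K_\nu(\kappa r)F(y,r)\,dr .
\end{align*}
By the asymptotics of $I_\nu$ and $K_\nu$ at $0$ and at $\infty$, it belongs to $t^{\frac12+\nu}\cS$. Uniqueness holds since, for fixed $y$, every decaying solution of $\cL_0v=0$ is a multiple of $e$.

For (c), we fix $y$ and integrate by parts to obtain
\begin{align*}
\eta\int_\delta^\infty t^{k-2}e^2\,dt=(e\,\p_tv-v\,\p_te)\big|_{t=\delta}.
\end{align*}
As $\delta\to0$, both sides have expansions in the powers $\delta^j$ and $\delta^{j\pm2\nu}$ with integers $j\geq0$. No logarithms occur, because $k\geq1$ and $2\nu\notin\Z$. The constant term on the right is $2\nu\gamma_+v$. The constant term on the left is the value at $\zeta=k$ of the meromorphic continuation of $\zeta\mapsto\eta\int_0^\infty t^{\zeta-2}e^2\,dt$. It is computed from \cite[6.576.4]{GR}:
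\begin{align*}
\int_0^\infty t^{\zeta-1}K_\nu(t)^2\,dt=\frac{2^{\zeta-3}}{\Gamma(\zeta)}\,\Gamma\big(\tfrac\zeta2\big)^2\,\Gamma\big(\tfrac\zeta2+\nu\big)\,\Gamma\big(\tfrac\zeta2-\nu\big),\qquad\re\zeta>2\re\nu .
\end{align*}
This yields the stated value, which is finite and non-zero since $2\nu\notin\Z$.
\end{proof}

\subsection{Construction of approximate solutions -- expansion and error bounds}

\begin{prop}
\label{prop:expansion}
Let $L$ be a well-posed Hardy operator. There are $v_1,v_2,\ldots\in\cS_\nu$, given by \eqref{eq:hierarchy} below, such that for every integer $R\geq0$, uniformly on $Y$ as $N\to\infty$,
\begin{align*}
S_Lf_N=N^{2\nu}e^{iN\alpha\cdot y}\sum_{r=0}^RN^{-r}\gamma_+v_r+O(N^{2\re\nu-R-1}).
\end{align*}
\end{prop}

\begin{proof}
\emph{Step 1: Expansion of the operator.} In the collar,
$L=-\p_x^2-\frac12(\p_x\log\det h)\p_x-\D_{h(x)}+q$.
We substitute $x=t/N$ and expand $h$ and $x^2q$ in $x$. For each $J\geq1$ this gives
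\begin{align*}
N^{-2}e^{-iN\alpha\cdot y}Le^{iN\alpha\cdot y}=\sum_{r=0}^JN^{-r}\cL_r+N^{-J-1}\mathcal R_{J,N}.
\end{align*}
For $r\geq1$, $\cL_r$ is a differential operator in $(y,t)$ of order at most one in $t$. Its coefficients are smooth in $y$ and polynomial in $t$, apart from a zeroth order term in $\cL_1$ which is proportional to $t^{-1}$. The remainder $\mathcal R_{J,N}$ has the same form, with additional factors which are smooth functions of $(y,t/N)$ and non-negative powers of $N^{-1}$. Therefore, these operators map $\cS_\nu$ to $t^{-1}\cS_\nu$. After a cut-off in $t/N$, the remainder does so uniformly in $N$.

\emph{Step 2: The hierarchy of ODEs.} Starting from $v_0$, we use Lemma \ref{lem:ode}(b) to solve
\begin{align}
\label{eq:hierarchy}
\cL_0v_r=-\sum_{l=1}^r\cL_lv_{r-l},\qquad\gamma_-v_r=0,\qquad r\geq1 .
\end{align}
We define $u_N\in\A$ by
\begin{align*}
u_N:=\chi(2x/\epsilon_0)\,N^{\nu-\frac12}e^{iN\alpha\cdot y}\sum_{r=0}^JN^{-r}v_r(y,Nx).
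\end{align*}
Then $\gamma_-u_N=f_N$ and $\gamma_+u_N=N^{2\nu}e^{iN\alpha\cdot y}\sum_{r\leq J}N^{-r}\gamma_+v_r$.

\emph{Step 3: Error bounds.} By \eqref{eq:hierarchy}, the terms of relative order $N^0,\dots,N^{-J}$ in $Lu_N$ cancel. Terms in which the cut-off is differentiated are $O(N^{-\infty})$. Each derivative costs at most a factor $N$. Hence, $Lu_N=x^{-\frac12-\nu}F_-+x^{-\frac12+\nu}F_+$ with
\begin{align*}
\|F_\pm\|_{C^M(\X)}\leq C_{J,M}N^{M+2\re\nu-J}\quad\mbox{ for all }M.
\end{align*}
By Lemma \ref{lem:forward}(b), there is an $M$, depending only on $L$, such that $\|S_Lf_N-\gamma_+u_N\|_{L^\infty(Y)}$ is bounded by a constant times these norms. It remains to choose $J=R+M+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bdry}]
If the claim fails, then by \eqref{eq:hardy} there are $k\in\N$ and a function $Q_k\not\equiv0$ on $Y$ with $q_1-q_2=x^{k-2}Q_k(y)+O(x^{k-1})$. We choose $\eta$ with $\eta Q_k\not\equiv0$ and apply Proposition \ref{prop:expansion} to both operators. Since $\bar g_1-\bar g_2$ is flat, $\cL_r^{(1)}=\cL_r^{(2)}$ for $r<k$ and $\cL_k^{(1)}-\cL_k^{(2)}=t^{k-2}Q_k$. Thus $v_r^{(1)}=v_r^{(2)}$ for $r<k$, and
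\begin{align*}
\cL_0\big(v_k^{(1)}-v_k^{(2)}\big)=-Q_kt^{k-2}v_0 .
\end{align*}
By Lemma \ref{lem:ode}(c),
\begin{align*}
\lim_{N\to\infty}N^{k-2\nu}e^{-iN\alpha\cdot y}(S_{L_1}-S_{L_2})f_N=-b_{k,\nu}\kappa^{2\nu-k}\eta Q_k\not\equiv0 ,
\end{align*}
which contradicts $S_{L_1}=S_{L_2}$.
\end{proof}

\subsection{Transfer of tempered solutions}

\begin{prop}
\label{prop:transfer}
Let the assumptions of Proposition \ref{prop:bdry} hold.
\begin{itemize}
\item[(a)] For every tempered solution of $L_1u_1=0$ on $X_1$ there is a tempered solution of $L_2\tilde u=0$ on $X_2$ such that $u_1-\tilde u$ is flat in the collar.
\item[(b)] If $(\X_1,\bar g_1)=(\X_2,\bar g_2)=(\X,\bar g)$, then all tempered solutions of $L_ju_j=0$ satisfy
\begin{align}
\label{eq:orth}
\int_X(q_1-q_2)u_1u_2\,dV_{\bar g}=0 .
\end{align}
\end{itemize}
\end{prop}

\begin{proof}
By Proposition \ref{prop:bdry}, the operator $L_1-L_2$ has flat coefficients in the collar. Let $f\in C^\infty(Y)$, and let $v_j\in\A$ solve $L_jv_j=0$ on $X_j$ with $\gamma_-v_j=f$. In the collar, $L_1(v_1-v_2)=(L_2-L_1)v_2$ is flat and $\gamma_\pm(v_1-v_2)=0$. By Lemma \ref{lem:forward}(a), $v_1-v_2$ is flat.

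For (a), we set $\chi_0:=\chi(2x/\epsilon_0)$ and view $\chi_0u_1$ as a function on $X_2$. Then
\begin{align*}
F:=L_2(\chi_0u_1)=[L_2,\chi_0]u_1+\chi_0(L_2-L_1)u_1
\end{align*}
is flat. Let $r\in x^{\frac12+\nu}C^\infty(\X_2)$ solve $L_2r=F$. Lemma \ref{lem:forward}(c) and \eqref{eq:green} give
\begin{align*}
2\nu\int_Yf\gamma_+r\,dS=\int_{X_2}v_2F\,dV_{\bar g_2}=\lim_{\epsilon\to0}W_2^\epsilon(u_1,v_2)=\lim_{\epsilon\to0}W_1^\epsilon(u_1,v_1)=0 .
\end{align*}
The third equality holds because $v_1-v_2$ and $\bar g_1-\bar g_2$ are flat while $u_1$ and $v_j$ are tempered. The last one is \eqref{eq:green} on $X_1$. As $f$ is arbitrary, $\gamma_+r=0$. Thus $r$ is flat, and $\tilde u:=\chi_0u_1-r$ has the required properties.

For (b), we apply \eqref{eq:green} to $L_2$ and use that $W^\epsilon(\tilde u,u_2)=0$:
\begin{align*}
\int_{\{x>\epsilon\}}(q_2-q_1)u_1u_2\,dV_{\bar g}=W^\epsilon(u_1,u_2)=W^\epsilon(u_1-\tilde u,u_2)\to0\quad\mbox{ as }\epsilon\to0 .
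\end{align*}
\end{proof}

\section{The Two-Dimensional Problem -- Recovery of the Conformal Structure and of the Potential}
\label{sec:2D}

Let $(\X,\bar g)$ be a compact, connected, oriented surface with boundary. By attaching an exterior collar and extending $\bar g$, we embed $\X$ as a deformation retract into an open Riemann surface $X'$. We use three classical facts about $X'$.
\begin{itemize}
\item There is a holomorphic function $z:X'\to\C$ without critical points \cite{GN67}.
\item Holomorphic functions can be prescribed on finite sets \cite[\S26]{F81}.
\item There are holomorphic one-forms with arbitrary prescribed periods \cite[\S28]{F81}.
\end{itemize}
The metric $|dz|^2$ is conformal to $\bar g$. Hence, up to a smooth positive factor, a Hardy operator is of the form $-\D+q$, where $\D=4\p\db$, $\p=\p_z$, and $q$ is tempered with $|q|\leq Cx^{-2}$. This factor changes neither the solutions nor, up to constants, the estimates below. In Sections \ref{sec:carl2} and \ref{sec:buk} we work with $|dz|^2$.

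\subsection{A Carleman estimate with a singular weight}
\label{sec:carl2}

\begin{lem}
\label{lem:carl2}
Let $L=-\D+q$ with $|q|\leq Cx^{-2}$. For every sufficiently large $K$ there is a constant $C_K$ such that the following holds for all real $\psi\in C^\infty(\X)$ with $\D\psi\geq0$.
\begin{itemize}
\item[(a)] Every flat $v$ satisfies
\begin{align}
\label{eq:carl2}
\big\|(1+\D\psi)^{\frac12}x^{-K}e^\psi\nabla v\big\|+\big\|(1+|\nabla\psi|)x^{-K}e^\psi v\big\|\leq C_K\big\|x^{-K}e^\psi Lv\big\| .
\end{align}
\item[(b)] If the right hand side below is finite, then $Lr=F+\db G$ has a solution with
\begin{align*}
\big\|x^Ke^{-\psi}r\big\|\leq C_K\big\|(1+|\nabla\psi|)^{-1}x^Ke^{-\psi}F\big\|+C_K\big\|(1+\D\psi)^{-\frac12}x^Ke^{-\psi}G\big\| .
\end{align*}
\item[(c)] If $F$ is tempered, then $\db b=F$ has a tempered solution.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: The weight.} For $C_0$ large, $\phi_*:=-\log x+C_0|z|^2$ satisfies
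\begin{align*}
\D\phi_*=x^{-2}|\nabla x|^2-x^{-1}\D x+4C_0\geq c_0x^{-2}
\end{align*}
with some $c_0>0$. Let $\phi:=\psi+K\phi_*$ and $m:=c_0Kx^{-2}$. Then $\D\phi\geq m+\D\psi$. If $K$ is large, then also $|\nabla\log m|^2\leq m$ and $|q|\leq m/2$.

\emph{Step 2: The estimate for the Laplacian.} Let $v\in C_c^\infty(X)$. The operator $T:=e^\phi\db e^{-\phi}$ satisfies $[T^*,T]=\frac12\D\phi$, and so does $e^\phi\p e^{-\phi}$. Therefore,
\begin{align}
\label{eq:horm}
\int e^{2\phi}|\db v|^2\geq\frac12\int e^{2\phi}\D\phi\,|v|^2,\qquad\int e^{2\phi}|\p v|^2\geq\frac12\int e^{2\phi}\D\phi\,|v|^2 .
\end{align}
We apply the first inequality to $\p v$ and the second one to $\db v$. Since $|\nabla v|^2=2|\p v|^2+2|\db v|^2$, this gives
\begin{align}
\label{eq:grad}
\int e^{2\phi}|\D v|^2\geq2\int e^{2\phi}\D\phi\,|\nabla v|^2 .
\end{align}
Next, with $\tilde v:=e^\phi v$, an integration by parts shows that
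\begin{align*}
\int e^{2\phi}m|\nabla v|^2=\int m|\nabla\tilde v|^2+\int\big(m|\nabla\phi|^2+m\D\phi+\nabla m\cdot\nabla\phi\big)|\tilde v|^2\geq\frac12\int m\big(|\nabla\phi|^2+m\big)|\tilde v|^2 .
\end{align*}
Here we used $|\nabla m\cdot\nabla\phi|\leq\frac m2(|\nabla\phi|^2+|\nabla\log m|^2)$. Consequently,
\begin{align}
\label{eq:zero}
\int e^{2\phi}|\D v|^2\geq\int e^{2\phi}m\big(|\nabla\phi|^2+m\big)|v|^2 .
\end{align}

\emph{Step 3: Conclusion.} By \eqref{eq:zero}, $\|e^\phi qv\|\leq\frac12\|e^\phi\D v\|$, and hence $\|e^\phi\D v\|\leq2\|e^\phi Lv\|$. Moreover, $e^\phi$ is comparable to $x^{-K}e^\psi$, and $|\nabla\psi|\leq|\nabla\phi|+C_Km^{1/2}$. Thus \eqref{eq:grad} and \eqref{eq:zero} imply \eqref{eq:carl2} for $v\in C_c^\infty(X)$. For flat $v$, we apply this to $(1-\chi(x/\delta))v$ and let $\delta\to0$.

By (a), the functional $x^{-K}e^\psi Lv\mapsto\int(Fv-G\db v)$, $v\in C_c^\infty(X)$, is well-defined and bounded on a subspace of $L^2$. The Hahn--Banach theorem gives (b). The same argument, applied to \eqref{eq:horm} with $\psi=0$, solves $\db b=F$ with $\|x^Kb\|\leq C_K\|x^KF\|$. For large $K$ this yields (c).
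\end{proof}

\subsection{Recovery of the conformal structure}
\label{sec:conf}

We now assume the hypotheses of Theorem 1*. If we replace $\bar g_j$ by $e^{2\theta_j}\bar g_j$ with $\theta_j|_Y=0$, and $q_j$ by $e^{-2\theta_j}q_j$, then $L_j$ remains a well-posed Hardy operator and $S_{L_j}$ is unchanged. We choose the first normal derivative of $\theta_j$ so that $Y$ becomes geodesic. The higher normal derivatives can be chosen recursively so that the Gauss curvature $\mathcal K_j$ vanishes to infinite order on $Y$, and Borel's lemma provides such a $\theta_j$. With $y$ the arc length on $Y$, we then have $\bar g_j=dx^2+J_j^2dy^2$, where $J_j=1$ and $\p_xJ_j=0$ on $Y$, and $\p_x^2J_j=-\mathcal K_jJ_j$. Hence, $J_j-1$ is flat, and so is $\bar g_1-\bar g_2$. Propositions \ref{prop:bdry} and \ref{prop:transfer} therefore apply.

\begin{prop}
\label{prop:DN}
Let $\varphi_j\in C^\infty(\X_j)$ be real and harmonic with $\varphi_1|_Y=\varphi_2|_Y$. Then $\p_x\varphi_1=\p_x\varphi_2$ on $Y$.
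\end{prop}

\begin{proof}
\emph{Step 1: Reduction.} Integrating the real parts of holomorphic one-forms with imaginary periods, we obtain harmonic functions $\varphi$ on $\X_1$ for which $*d\varphi$ has arbitrary real periods. Every harmonic function is therefore a linear combination of ones for which these periods lie in $2\pi\Z$. By linearity, we may assume that $\varphi_1$ is of this type and is not constant. Then $\varphi_1=\log|H|$ for a nowhere vanishing holomorphic function $H\in C^\infty(\X_1)$. Since $\int_Y\p_x\varphi_j\,dS=0$ for both $j$, it suffices to prove that
\begin{align}
\label{eq:ineq}
\p_x\varphi_1\leq\p_x\varphi_2\quad\mbox{ on }Y .
\end{align}
We fix $K$ such that Lemma \ref{lem:carl2} holds on both surfaces and $K\geq2$. Below, $\tau$ is a large integer, and all constants are independent of $\tau$. We say that a family $(u^\tau)$ of solutions is \emph{$\varphi$-moderate} if $\|x^{C}e^{-\tau\varphi}u^\tau\|\leq\tau^C$ for some $C$. By \eqref{eq:interior}, this implies that for some $C'$
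\begin{align*}
|u^\tau|+|\nabla u^\tau|+|\nabla^2u^\tau|\leq(\tau/x)^{C'}e^{\tau\varphi}.
\end{align*}

\emph{Step 2: A solution on the first surface.} We have $L_1H^\tau=q_1H^\tau$. Lemma \ref{lem:carl2}(b) with $\psi=\tau\varphi_1$ gives a solution $u_1=H^\tau(1+r_\tau)$ of $L_1u_1=0$ with
\begin{align*}
\|x^Kr_\tau\|\leq C\big\|(1+\tau|\nabla\varphi_1|)^{-1}x^Kq_1\big\|\to0 ,
\end{align*}
by dominated convergence. Thus $u_1$ is $\varphi_1$-moderate. For a fixed closed disc $D\subset X_1$ we also have
\begin{align}
\label{eq:lower}
\|e^{-\tau\varphi_1}u_1\|_{L^2(D)}\geq c>0 .
\end{align}
Let $u_2$ be the solution on $X_2$ which Proposition \ref{prop:transfer}(a) associates with $u_1$.

\emph{Step 3: The family $u_2$ is $\varphi_2$-moderate.} Let $\chi_\tau:=\chi(\tau x)$. The function $v:=u_2-\chi_\tau u_1$ is flat on $\X_2$, and
\begin{align*}
L_2v=-[L_2,\chi_\tau]u_1-\chi_\tau(L_2-L_1)u_1 .
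\end{align*}
On $\supp\chi_\tau$ we have $\tau|\varphi_1-\varphi_2|\leq C$. The commutator is supported where $x\geq\frac1{2\tau}$, and $L_2-L_1$ has flat coefficients. Since $u_1$ is $\varphi_1$-moderate, it follows that $\|x^{-K}e^{-\tau\varphi_2}L_2v\|\leq\tau^C$. Estimate \eqref{eq:carl2} with $\psi=-\tau\varphi_2$ now gives $\|e^{-\tau\varphi_2}v\|\leq\tau^{C}$ with a larger $C$. As $u_2=v+\chi_\tau u_1$, the claim follows.

\emph{Step 4: Proof of \eqref{eq:ineq}.} Suppose that \eqref{eq:ineq} fails at some point. Then there are an open arc $I\subset Y$ and $c_1>0$ such that
\begin{align}
\label{eq:gap}
\varphi_2-\varphi_1\leq-c_1x\quad\mbox{ for }y\in I\mbox{ and small }x .
\end{align}
Let $\beta\in C_c^\infty(I;[0,1])$ be equal to one on an open arc $I'$. Let $\omega$ be the harmonic function on $\X_1$ whose boundary values are given by a non-negative, non-zero function in $C_c^\infty(I')$. Then $\min_D\omega>0$. We define
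\begin{align*}
\chi^\sharp:=\beta(y)\chi(\sqrt\tau x)+(1-\beta(y))\chi(\tau x),\qquad v:=u_1-\chi^\sharp u_2,\qquad\psi:=-\tau\varphi_1+M(\log\tau)\,\omega ,
\end{align*}
where $M>0$ is a parameter. The function $v$ is flat on $\X_1$, the weight $\psi$ is harmonic, and
\begin{align*}
L_1v=-[L_1,\chi^\sharp]u_2-\chi^\sharp(L_1-L_2)u_2 .
\end{align*}
On $\supp\chi^\sharp$ we have $x\leq\tau^{-1/2}$ and, by \eqref{eq:gap}, $\tau(\varphi_2-\varphi_1)\leq C$. Using Step 3, we estimate the contributions to $\|x^{-K}e^\psi L_1v\|$ for fixed $M$ and $\tau\to\infty$.
\begin{itemize}
\item The term $\chi^\sharp(L_1-L_2)u_2$ contributes $O(\tau^{-\infty})$, since the coefficients are flat and $x\leq\tau^{-1/2}$.
\item For $y\in I'$, the commutator is supported where $x\geq\frac12\tau^{-1/2}$. There $e^{\tau(\varphi_2-\varphi_1)}\leq e^{-c_1\sqrt\tau/2}$, so this part also contributes $O(\tau^{-\infty})$.
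\item For $y\notin I'$, we have $\omega\leq Cx\leq C\tau^{-1/2}$, and hence $\tau^{M\omega}\leq2$ for large $\tau$. The commutator is supported where $x\geq\frac1{2\tau}$. This part contributes at most $\tau^{C_1}$, with $C_1$ \emph{independent of $M$}.
\end{itemize}
For large $\tau$ we have $v=u_1$ on $D$. Therefore, \eqref{eq:lower} and \eqref{eq:carl2} imply that
\begin{align*}
c\,\tau^{M\min_D\omega}\leq\|e^\psi u_1\|_{L^2(D)}\leq C\tau^{C_1}.
\end{align*}
This is impossible if $M\min_D\omega>C_1$, which proves \eqref{eq:ineq}.
\end{proof}

\subsection{Solutions with a quadratic phase}
\label{sec:buk}

Let $p\in X$ with $z(p)\notin z(Y)$. We set $\zeta:=z-z(p)$ and $\Phi:=\zeta^2$. The critical points of $\Phi$ in $\X$ form the finite set $Z:=\{\zeta=0\}\subset X$, and all of them are non-degenerate. Let $a$ be holomorphic on $X'$ with $a(p)=1$ and $a=0$ on $Z\setminus\{p\}$.

\begin{lem}
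\label{lem:buk}
Let $q$ be tempered with $|q|\leq Cx^{-2}$. There are $K$ and a function $a_1$ with $\|x^Ka_1\|<\infty$ such that, for real $\tau$ with $|\tau|$ large, the equation $(-\D+q)u=0$ has a tempered solution
\begin{align*}
u=e^{\tau\Phi}\big(a+\tau^{-1}a_1+r_\tau\big),\qquad\|x^Kr_\tau\|=O(|\tau|^{-10/9}).
\end{align*}
\end{lem}

\begin{proof}
By Lemma \ref{lem:carl2}(c), there is a tempered $b$ with $4\db b=qa$. After subtracting a holomorphic function on $X'$, we may assume that $b=0$ on $Z$. Then $a_1:=b/(2\zeta)$ satisfies $|\nabla^ka_1|\leq C|\zeta|^{-k}$ near $Z$ for $k\leq2$. We set
\begin{align*}
\epsilon:=|\tau|^{-4/9},\qquad\chi_\epsilon:=\chi(|\zeta|/\epsilon),\qquad w_\tau:=\tau^{-1}(1-\chi_\epsilon)a_1 .
\end{align*}
Since $e^{-\tau\Phi}\D e^{\tau\Phi}=4\db(\p+2\tau\zeta)$, we obtain for $L=-\D+q$
\begin{align*}
L\big(e^{\tau\Phi}(a+w_\tau)\big)=e^{\tau\Phi}Lw_\tau+4\db\big(e^{\tau\Phi}\chi_\epsilon b\big).
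\end{align*}
The function $Lw_\tau$ vanishes for $|\zeta|<\epsilon/2$. For $K$ large, it satisfies $x^K|Lw_\tau|\leq C|\tau|^{-1}|\zeta|^{-2}$. Moreover, $|\chi_\epsilon b|\leq C\epsilon$.

We apply Lemma \ref{lem:carl2}(b) with $\psi:=\tau\re\Phi+(\epsilon^2+|\zeta|^2)^{1/2}$. The second summand is uniformly bounded, and
\begin{align*}
1+|\nabla\psi|\geq2|\tau||\zeta|,\qquad\D\psi\geq(\epsilon^2+|\zeta|^2)^{-1/2}.
\end{align*}
Hence, there is an exact solution $u=e^{\tau\Phi}(a+w_\tau+\tilde r)$ with
\begin{align*}
\|x^K\tilde r\|\leq C\tau^{-2}\Big(\int_{\{|\zeta|\geq\epsilon/2\}}|\zeta|^{-6}\Big)^{\frac12}+C\epsilon^{\frac12}\|\chi_\epsilon b\|\leq C\big(\tau^{-2}\epsilon^{-2}+\epsilon^{\frac52}\big)\leq C|\tau|^{-10/9}.
\end{align*}
Finally, $\|w_\tau-\tau^{-1}a_1\|\leq C\epsilon|\tau|^{-1}$, which is smaller still.
\end{proof}

\subsection{Proof of Theorems 1* and \ref{thm:2D}}

\begin{proof}[Proof of Theorem 1*]
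By Proposition \ref{prop:DN}, the Dirichlet-to-Neumann maps of $\D_{\bar g_1}$ and $\D_{\bar g_2}$ agree. The theorem of Lassas and Uhlmann \cite{LU01} (see also \cite{Be03}) states that two compact, connected surfaces with the same boundary and the same Dirichlet-to-Neumann map are related by a conformal diffeomorphism which fixes the boundary. We thus obtain $\Psi$ with $\Psi|_Y=\mathrm{id}$ and $\Psi^*\bar g_2=c\,\bar g_1$. As the induced metrics agree, $c|_Y=1$.

We pull $L_2$ back by $\Psi$ and multiply it by $c$. The result is the well-posed Hardy operator $-\D_{\bar g_1}+c\,(q_2\circ\Psi)$, which still has the Dirichlet-to-Neumann map $S_{L_2}$. It therefore remains to show that $q_1=q_2$ if $(\X_1,\bar g_1)=(\X_2,\bar g_2)$.

In this case $q_1-q_2$ is flat by Proposition \ref{prop:bdry}, and \eqref{eq:orth} holds. Both statements are conformally invariant, so we may pass to the metric $|dz|^2$. Let $Q$ be the difference of the corresponding potentials. We take $u_1$ from Lemma \ref{lem:buk}. For $u_2$ we take the complex conjugate of the solution which the lemma provides for $\overline{q_2}$ and $-\tau$. Since $x^{-K}Q$ is bounded for every $K$, identity \eqref{eq:orth} becomes
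\begin{align*}
0=\int_Xe^{2i\tau\im\Phi}Q|a|^2+\frac1\tau\int_Xe^{2i\tau\im\Phi}F+o(\tau^{-1})\quad\mbox{ as }\tau\to\infty,
\end{align*}
with a function $F\in L^1(X)$ which is independent of $\tau$. As $d\im\Phi\neq0$ outside of $Z$, the second integral tends to zero by the Riemann--Lebesgue lemma. The extension of $Q|a|^2$ by zero belongs to $C_c^\infty(X')$. By the method of stationary phase, the first integral equals $\frac{\pi}{2\tau}Q(p)+O(\tau^{-2})$. Hence, $Q(p)=0$. The map $z$ is open and $z(Y)$ has measure zero. Therefore, the points $p$ with $z(p)\notin z(Y)$ are dense, and $Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2D}]
For $n=1$, \eqref{eq:L} reads $q_j\bar g_j=(V_j-E)g_j$. Theorem 1* gives a conformal map $\Psi$ with $\Psi^*(q_2\bar g_2)=q_1\bar g_1$, and this is \eqref{eq:gauge}. Evaluating \eqref{eq:gauge} on $Y$ and using $E\neq0$, we find $c|_Y=1$.
\end{proof}

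\section{The Higher-Dimensional Problem -- Conformally Euclidean Metrics on Convex Domains}
\label{sec:nD}

Let $X\subset\R^{n+1}$ be bounded, convex and smooth. We denote its points by $z$ and assume that $0\in X$. Let $\mu_X$ be the Minkowski functional of $X$. We choose a smooth, convex, non-decreasing function $\vartheta$ with $\vartheta=0$ on $[0,\frac12]$ and $\vartheta(1)=1$. Then $\varrho:=1-\vartheta\circ\mu_X$ is a smooth, \emph{concave} defining function with $0<\varrho\leq1$ in $X$.

\subsection{A Carleman estimate with a singular weight}

\begin{lem}
\label{lem:carln}
Let $q$ be measurable with $|q|\leq Cx^{-2}$. For every sufficiently large $K$ there are $C_K$ and $\tau_K$ such that for all $\theta\in\mathbb S^n$, all $\tau\geq\tau_K$ and all flat $u$,
\begin{align*}
\tau\big\|x^{-K}e^{\tau\theta\cdot z}u\big\|\leq C_K\big\|x^{-K}e^{\tau\theta\cdot z}(-\D+q)u\big\| .
\end{align*}
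\end{lem}

\begin{proof}
It suffices to consider $u\in C_c^\infty(X)$. Let
\begin{align*}
\phi:=\tau\theta\cdot z+\tfrac M2|z|^2-K\log\varrho,\qquad v:=e^\phi u,\qquad T:=\nabla\varrho\cdot\nabla .
\end{align*}
In Steps 1 and 2, $C$ denotes constants which depend only on $\varrho$.

\emph{Step 1: The commutator.} The symmetric and antisymmetric parts of $e^\phi\D e^{-\phi}$ are $\D+|\nabla\phi|^2$ and $-2\nabla\phi\cdot\nabla-\D\phi$. Computing their commutator gives
\begin{align*}
\|e^\phi\D u\|^2\geq\int4\phi''(\nabla v,\nabla\bar v)+\big(4\phi''(\nabla\phi,\nabla\phi)-\D^2\phi\big)|v|^2 .
\end{align*}
By concavity, $\phi''\geq M\,\mathrm{Id}+K\varrho^{-2}\nabla\varrho\otimes\nabla\varrho$. Also, $|\D^2\phi|\leq CK\varrho^{-4}$. Hence,
\begin{align}
\label{eq:comm}
\|e^\phi\D u\|^2\geq4K\mathcal I+\int\big(4M|\nabla\phi|^2-CK\varrho^{-4}\big)|v|^2,\qquad\mathcal I:=\int\varrho^{-2}\big(|Tv|^2+|T\phi|^2|v|^2\big).
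\end{align}

\emph{Step 2: A lower bound for $\mathcal I$.} We expand $\int\varrho^{-2}|Tv+(T\phi)v|^2\geq0$ and integrate by parts:
\begin{align*}
\mathcal I\geq\int\nabla\cdot\big(\varrho^{-2}(T\phi)\nabla\varrho\big)|v|^2\geq\int\big(\varrho^{-2}T^2\phi-C\varrho^{-3}|T\phi|\big)|v|^2\geq\int\big(\varrho^{-2}T^2\phi-C\varrho^{-4}\big)|v|^2-\mathcal I .
\end{align*}
Furthermore,
\begin{align*}
T^2\phi=\phi''(\nabla\varrho,\nabla\varrho)+\varrho''(\nabla\varrho,\nabla\phi)\geq K\varrho^{-2}|\nabla\varrho|^4-C|\nabla\phi| .
\end{align*}
Inserting this into \eqref{eq:comm}, we obtain $\|e^\phi\D u\|^2\geq\int\mathcal W|v|^2$, where
\begin{align*}
\mathcal W:=2K^2\varrho^{-4}|\nabla\varrho|^4+4M|\nabla\phi|^2-CK\varrho^{-2}|\nabla\phi|-CK\varrho^{-4}.
\end{align*}

\emph{Step 3: Choice of the parameters.} We fix $c_0,\varrho_0>0$ such that $|\nabla\varrho|^4\geq c_0$ on $\{\varrho\leq\varrho_0\}$. We then fix $M$ with $4M\geq1+C^2/(2c_0)$ and take $K\geq2C/c_0$. By Young's inequality,
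\begin{align*}
\mathcal W\geq\big(2|\nabla\varrho|^4-c_0\big)K^2\varrho^{-4}+|\nabla\phi|^2 .
\end{align*}
We also have $|\nabla\phi|\geq\tau-C_K\varrho^{-1}$. Considering the regions $\{\varrho\leq\varrho_0\}$ and $\{\varrho>\varrho_0\}$ separately, we find for $\tau\geq\tau_K$ that
\begin{align*}
\mathcal W\geq c_0K^2\varrho^{-4}+\tfrac12|\nabla\phi|^2\geq\tfrac{c_0}{2}K^2\varrho^{-4}+c_K\tau^2
\end{align*}
with some $c_K>0$. For $K$ large, the first term is at least $4|q|^2$, so that the potential can be absorbed. As $e^\phi$ is comparable to $x^{-K}e^{\tau\theta\cdot z}$, the claim follows.
\end{proof}

\subsection{Proof of Theorems 2* and \ref{thm:nD}}

\begin{proof}[Proof of Theorem 2*]
By Proposition \ref{prop:bdry}, $q_1-q_2$ is flat. Let $\xi\in\R^{n+1}$. Since $n+1\geq3$, there are orthonormal vectors $\theta,\theta'$ which are orthogonal to $\xi$. As in \cite{SU87}, we set
\begin{align*}
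\zeta_{1,2}:=\tfrac i2\xi\pm\Big(\tau\theta+i\sqrt{\tau^2-|\xi|^2/4}\,\theta'\Big),
\end{align*}
so that $\zeta_j\cdot\zeta_j=0$ and $\zeta_1+\zeta_2=i\xi$. Lemma \ref{lem:carln} and the Hahn--Banach theorem provide solutions of $L_j(e^{\zeta_j\cdot z}r_j)=-q_je^{\zeta_j\cdot z}$ with
\begin{align*}
\|x^Kr_j\|\leq C_K\tau^{-1}\|x^Kq_j\| ,
\end{align*}
where $K\geq2$ is fixed. The functions $u_j:=e^{\zeta_j\cdot z}(1+r_j)$ are tempered solutions of $L_ju_j=0$. We insert them into \eqref{eq:orth} and let $\tau\to\infty$. As $x^{-2K}(q_1-q_2)$ is bounded, we obtain $\int_X(q_1-q_2)e^{i\xi\cdot z}\,dz=0$ for all $\xi$. Hence, $q_1=q_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nD}]
Let $w_j:=\rho_j^{-\frac{n-1}2}$. By Theorem 2* and \eqref{eq:L},
\begin{align}
\label{eq:qq}
\frac{\D w_1}{w_1}+\frac{V_1-E}{\rho_1^2}=\frac{\D w_2}{w_2}+\frac{V_2-E}{\rho_2^2}.
\end{align}
This proves (i). For (ii), we write $w_2=(1+\omega)w_1$ with $\omega\in xC^\infty(\X)$. Then \eqref{eq:qq} becomes
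\begin{align*}
\D\omega+2\nabla\log w_1\cdot\nabla\omega=E\rho_1^{-2}(1+\omega)\big((1+\omega)^{\frac4{n-1}}-1\big).
\end{align*}
If $\omega=x^k\omega_k(y)+O(x^{k+1})$ with $k\in\N$, the coefficients of $x^{k-2}$ give $k(k-n)\omega_k=\frac{4E}{n-1}\omega_k$. By assumption, $\omega_k=0$. Hence $\omega$ is flat, and so is $u:=w_2-w_1$.

Let $q$ be the common value in \eqref{eq:qq}. Both $w_j$ solve $\D w_j=qw_j+Ew_j^{\frac{n+3}{n-1}}$, and $w_j^{\frac4{n-1}}=\rho_j^{-2}$. By the mean value theorem, $(-\D+\tilde q)u=0$ for a function $\tilde q$ with $|\tilde q|\leq Cx^{-2}$. Lemma \ref{lem:carln} yields $u=0$, that is, $g_1=g_2$.
\end{proof}

\section{Proof of the Applications from Theorems \ref{thm:two} and \ref{thm:cond}}
\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $E\neq E'$ be the two energies. For surfaces, Theorem \ref{thm:2D} gives two conformal maps $\Psi,\Psi'$ which fix $Y$. The map $\Theta:=\Psi^{-1}\circ\Psi'$ is holomorphic and fixes $Y$, so $z\circ\Theta=z$. As $z$ is locally injective, $\Theta$ is the identity near $Y$, and hence everywhere. Subtracting the two versions of \eqref{eq:gauge}, we get $c\,(E-E')=E-E'$. Thus $c=1$ and $V_2\circ\Psi=V_1$.

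In higher dimensions, subtracting the two versions of \eqref{eq:qq} gives $\rho_1=\rho_2$, and then $V_1=V_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Let $\sigma=x^{1-2\nu}a$. The substitution $u=\sigma^{1/2}v$ transforms the conductivity equation into $Lu=0$, where $L=-\D+\sigma^{-1/2}\D\sigma^{1/2}$. This is a Hardy operator. It is of the form \eqref{eq:L} with $\rho=x$ and a real $V\in xC^\infty(\X)$. If $u\in x^{\frac12+\nu}C^\infty(\X)$ solves $Lu=0$, then $v$ is continuous on $\X$ and vanishes on $Y$, so $v=0$ by the maximum principle. By Proposition \ref{prop:wp}, $L$ is well-posed.

The solution with boundary values $f$ is therefore of the form $v=F+x^{2\nu}G$ with $F,G\in C^\infty(\X)$. The coefficient of $x^{-2\nu}$ in the equation shows that $\p_xF=0$ on $Y$. Consequently,
\begin{align*}
\Lambda_\sigma f=2\nu\,aG|_Y=2\nu\,a^{1/2}S_L(a^{1/2}f).
\end{align*}
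Proposition \ref{prop:expansion} with $R=0$ gives
\begin{align*}
\lim_{N\to\infty}N^{-2\nu}e^{-iN\alpha\cdot y}\Lambda_\sigma f_N=2\nu d_\nu\kappa^{2\nu}a\eta .
\end{align*}
Hence, $\Lambda_{\sigma_1}=\Lambda_{\sigma_2}$ implies that $a_1=a_2$ on $Y$ and that $S_{L_1}=S_{L_2}$. By Theorem 2*, $L_1=L_2$. Now $\sigma_1^{1/2},\sigma_2^{1/2}\in\A$ solve the same equation and have the same trace $\gamma_-$. They coincide by Lemma \ref{lem:forward}(b).
\end{proof}

\end{document}
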